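\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}

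\title[Eigenvalues of Dehn twists]{Hodge integrals, eigenvalues of Dehn twists\\ and congruences for Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a linear representation of a mapping class group of genus at least three, the eigenvalues of a Dehn twist are roots of unity. We determine how their orders constrain their multiplicities. If the complement of the twisting curve has genus $g$, an eigenvalue of order $m$ has multiplicity divisible by $m^{g-1}$, up to an explicit constant involving only primes $p\leqslant g$. The key input is an integrality property of $\lambda_g\lambda_{g-1}$ integrals on finite covers of the moduli space of curves. Representations built from Prym varieties show that the exponent $g-1$ is optimal. Two applications follow. First, the smallest representation in which a boundary twist has an eigenvalue of order $m$ has dimension comparable to $m^{g-1}$. Second, we obtain in every genus $g\geqslant 2$ a counterpart of Chen's congruence for components of Hurwitz spaces.
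\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}

\subsubsection{Eigenvalues of Dehn twists}
Let $\Sigma$ be a compact oriented surface and $T_c\in\Mod(\Sigma)$ the Dehn twist about a simple closed curve $c$. Once the genus is at least three, $T_c$ is quasi-unipotent in every finite-dimensional complex representation \cite{AS}, see also \cite{Bridson}. The reason is a determinant. The generalised eigenspace of an eigenvalue $\zeta$ is a representation of the mapping class group of $\Sigma\setminus c$, and this group has finite abelianisation. If $\zeta$ has order $m$ and multiplicity $\mu$, the outcome is
\begin{equation}\label{eqn: determinant bound}
m\mid 10\mu.
\end{equation}
Arguments of this kind go back to Anderson--Moore and Vafa in conformal field theory \cite{AM,Vafa}.

The bound \eqref{eqn: determinant bound} is linear in $m$ whatever the genus, and the known examples are far larger. For instance, the Weil representation of $\Sp_{2g}(\Z/m)$ has dimension $m^g$. The first problem we address is to find the correct power of $m$.

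\subsubsection{Congruences for Hurwitz spaces}
Fix a finite group $G$. Connected components of Hurwitz spaces of $G$-covers correspond to orbits of the mapping class group on surjections from a surface group to $G$. Character theory counts all the surjections together, but says little about a single orbit.

For covers of elliptic curves branched over one point, Chen \cite{Chen} proved that the size of each orbit is divisible by the ramification index, up to controlled factors. His proof compares the cotangent lines of the source and target curves on a compactified Hurwitz curve. Together with work of Bourgain--Gamburd--Sarnak it gives strong approximation for the Markoff equation at all large primes. The second problem we address is to find congruences in higher genus whose strength grows with the genus.

\subsection{Divisibility theorem}
Both problems are answered by one statement. Let $w_i$ be the denominator of $B_{2i}/2i$ in lowest terms, and for $g\geqslant 2$ set
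\begin{equation}\label{eqn: Kg}
K_g:=\frac{w_1w_2\cdots w_{g-1}}{2^{g-1}\,(2g-1)!!}.
\end{equation}
This is an integer with no prime factor larger than $g$ (Lemma~\ref{lem: Kg}). The first values are:
\[
\begin{array}{c|ccccc}
g & 2 & 3 & 4 & 5 & 6\\ \hline
K_g & 2 & 24 & 432 & 5760 & 34560
\end{array}
\]

\begin{mainthm}[Section~\ref{sec: divisibility}]\label{thm: A}
Let $c\subseteq\Sigma$ be a simple closed curve such that $\Sigma\setminus c$ has a component of genus at least $g$, where $g\geqslant 2$. Fix a finite-dimensional representation of $\Mod(\Sigma)$ over an algebraically closed field of any characteristic. Every eigenvalue of $T_c$ is a root of unity, and if it has order $m$ and multiplicity $\mu$ then:
\begin{enumerate}
\item $m^{g-1}$ divides $2^{2g-1}K_g\cdot\mu$. The factor $2^{2g-1}$ can be omitted if $c$ is the whole boundary of a genus $g$ subsurface without marked points.
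\item $m^{\lfloor (g-1)/3\rfloor}$ divides $\mu$.
\end{enumerate}
In particular, if every prime factor of $m$ exceeds $g$ then
\[ m^{g-1}\mid\mu. \]
\end{mainthm}

No finiteness, unitarity or semisimplicity is assumed. The second part has a smaller exponent but no constant, and so remains informative for $m=2,3$.

\subsection{Applications}

\subsubsection{Minimal dimensions}
Consider the surface of genus $g$ with one boundary component. Let $N_g(m)$ be the smallest dimension of a complex representation of its mapping class group in which the boundary twist has an eigenvalue of order $m$.

\begin{mainthm}[Section~\ref{sec: Prym}]\label{thm: B}
For all $g\geqslant 2$ and $m\geqslant 1$ we have
\[ \frac{m^{g-1}}{K_g}\leqslant N_g(m)\leqslant 16^g\, m^{g-1}. \]
For odd $m$ there is a representation of dimension $(4^g-1)m^{g-1}$ in which the boundary twist is a scalar of order $m$. The exponent $g-1$ in Theorem~\ref{thm: A} cannot be increased, for boundary curves or for non-separating curves, whichever constant depending on $g$ is allowed.
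\end{mainthm}

\subsubsection{Hurwitz spaces}
Let $B$ be a closed surface of genus $g$ with marked points $b_1,\ldots,b_n$, where $n\geqslant 1$. Fix a surjection
\[ \varphi\colon\pi_1(B\setminus\{b_1,\ldots,b_n\})\to G \]
onto a finite group, and let $\gamma\in G$ be the image of a small loop around $b_1$. Let $N$ be the size of the orbit of $\varphi$, taken up to conjugation in $G$, under the pure mapping class group. Thus $N$ counts the covers of a fixed marked curve which lie in the same component of the Hurwitz space as $\varphi$.

\begin{mainthm}[Section~\ref{sec: applications}]\label{thm: C}
Assume $g\geqslant 2$. Let $m$ be the order of $\gamma$ in $G/Z(G)$, and let $d$ be the index of $\langle\gamma\rangle Z(G)$ in the centraliser $C_G(\gamma)$. Then
\[ m^{g-1}\mid 2^{2g-1}K_g\cdot dN \qquad\text{and}\qquad m^{\lfloor (g-1)/3\rfloor}\mid dN. \]
If $n=1$ the factor $2^{2g-1}$ can be omitted.
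\end{mainthm}

For $G=\SL_2(\F_p)$ with $\gamma$ non-central of trace $\pm2$, every orbit therefore has size divisible by $p^{g-1}$ as soon as $p>g$. Chen's theorem involves the automorphisms of degenerate covers, whereas Theorem~\ref{thm: C} needs no information about the boundary. On the other hand it says nothing in genus one, so it complements his result and does not contain it.

\subsection{Proof strategy}
Theorem~\ref{thm: A} reduces to the case of a surface with two boundary components, whose twists act by scalars. Such a representation, of dimension $r$, defines a vector bundle on $\Mcal_{g,2}$ with Chern character
\[ r\cdot\exp(\alpha_1\psi_1+\alpha_2\psi_2), \]
where the denominators of $\alpha_1,\alpha_2$ are the orders of the scalars. Formulae of this shape are familiar for Verlinde bundles \cite{MOPPZ}. Integrality of the first Chern class is essentially \eqref{eqn: determinant bound}. Integrality in degree $k$ should give $m^k$, provided there is an integral way of evaluating classes of that degree.

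As in \cite{Chen} we compactify and integrate. The Chern character then acquires boundary corrections, which depend on all the other Dehn twists and are unknown. We remove them by multiplying with
\[ \lambda_g\lambda_{g-1}\psi_j, \]
which vanishes on the whole boundary. These test classes come from work of Faber \cite{Faber} and Buryak--Shadrin--Zvonkine \cite{BSZ} on the rational tautological ring. They leave room for exactly $g-1$ further degrees.

Three steps make the argument effective. We pass to level covers, where intersection numbers are integers. We use Grothendieck--Riemann--Roch to divide the test class by the numerator of $B_{2g}/2g$, which keeps irregular primes out of the constant. Finally we observe that the two resulting Hodge integrals are the even and odd parts of a single binomial power, so they cannot both be highly divisible by a prime.

\subsection{Prospects}
We do not know the optimal constant at primes $p\leqslant g$. Nor do we claim that the exponent in Theorem~\ref{thm: C} is optimal, since the extremal representations in Theorem~\ref{thm: B} are not permutation representations.

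\subsection{Outline of the paper}
\begin{itemize}
\item \textbf{Section~\ref{sec: bundles}.} We attach a vector bundle to a representation and extend it over a compactified level cover (Proposition~\ref{prop: bundle}).
\item \textbf{Section~\ref{sec: Hodge}.} We construct the integral test classes and evaluate them (Proposition~\ref{prop: integrality}).
\item \textbf{Section~\ref{sec: divisibility}.} We prove Theorem~\ref{thm: A}.
\item \textbf{Section~\ref{sec: Prym}.} We construct the Prym representations and prove Theorem~\ref{thm: B}.
\item \textbf{Section~\ref{sec: applications}.} We treat actions on finite sets and prove Theorem~\ref{thm: C}.
\end{itemize}

\subsection*{Conventions and notation}
Throughout, $g\geqslant 2$. Surfaces are compact, connected and oriented, and may carry marked points. Mapping classes fix the boundary and the marked points pointwise. Curves avoid the marked points and may be parallel to the boundary. We write $\Sigma_g^b$ for the surface of genus $g$ with $b$ boundary components and no marked points, $\Gamma_g^b$ for its mapping class group, and $T_1,\ldots,T_b$ for the boundary twists, which are central. Multiplicity means algebraic multiplicity. Moduli spaces are stacks over $\C$. We write $v_p$ for the $p$-adic valuation and $\e(x):=\exp(2\pi i x)$, and we set $(-1)!!=1$.

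\section{Flat bundles}\label{sec: bundles}

\subsection{Level covers}\label{sec: level}
Fix a prime $\ell\geqslant 3$ and let $U\to\Mcal_{g,2}$ be the \'etale cover parametrising symplectic level $\ell$ structures. It has degree
\begin{equation}\label{eqn: degree}
D_\ell:=|\Sp_{2g}(\F_\ell)|=\ell^{g^2}\prod_{i=1}^g(\ell^{2i}-1),
\end{equation}
and $U$ is a smooth variety. The normalisation of the stack $\Mbar_{g,2}$ in $U$ is a projective scheme, see \cite[Section~2.24]{deJong} and \cite{DeligneGabber}. Resolving its singularities, we obtain a morphism
\[ t\colon Y\to\Mbar_{g,2} \]
of degree $D_\ell$, where $Y$ is a smooth projective variety, $t^{-1}(\Mcal_{g,2})=U$, and $Y\setminus U$ is a simple normal crossings divisor.

Let $L_1,L_2$ be the cotangent lines at the markings and $\EE$ the Hodge bundle, with $\psi_j=c_1(L_j)$ and $\lambda_i=c_i(\EE)$. We use the same symbols for their pullbacks to $Y$. A rational cohomology class is called \textbf{integral} if it lifts to cohomology with integer coefficients. For any vector bundle $\Vcal$ the class $k!\ch_k(\Vcal)$ is integral, being an integer polynomial in the Chern classes.

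\subsection{The bundle of a representation}

\begin{proposition}\label{prop: bundle}
Let $W$ be a complex representation of $\Gamma_g^2$ of dimension $r$, on which $T_1,T_2$ act by scalars of finite orders $m_1,m_2$. There are a vector bundle $\Vcal$ on $\Mcal_{g,2}$ and rational numbers $\alpha_j\in(-1,0]$ with denominators $m_j$, such that
\begin{equation}\label{eqn: ch}
\ch(\Vcal)=r\cdot\exp(\alpha_1\psi_1+\alpha_2\psi_2)\in H^\star(\Mcal_{g,2};\Q).
\end{equation}
For every $\ell$, the pullback of $\Vcal$ to $U$ extends to a vector bundle on $Y$.
\end{proposition}

\begin{proof}
Let $X$ be the total space of $L_1\oplus L_2$ over $\Mcal_{g,2}$, and $Z_j\subseteq X$ the divisor where the $j$th coordinate vanishes. The fundamental group of $X^\circ:=X\setminus(Z_1\cup Z_2)$ is $\Gamma_g^2$, and a small loop around $Z_j$ is $T_j^{\pm1}$. Hence $W$ defines a flat holomorphic bundle on $X^\circ$.

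Take its Deligne extension $(\mathcal{W},\nabla)$ to $X$, normalised so that the eigenvalues of the residues have real part in $[0,1)$ \cite[Section~II.5]{DeligneODE}. The local monodromies are scalar. So in suitable local frames, and with $z_j$ a local equation for $Z_j$, we have
\[ \nabla=d-\alpha_1\frac{dz_1}{z_1}-\alpha_2\frac{dz_2}{z_2}, \]
where $\alpha_j\in(-1,0]$ has denominator $m_j$. Define $\Vcal$ as the restriction of $\mathcal{W}$ to $Z_1\cap Z_2=\Mcal_{g,2}$.

It suffices to check \eqref{eqn: ch} after pulling back to $U$. Choose a hermitian metric on $\mathcal{O}(Z_j)$, with curvature $\Theta_j$, and let $s_j$ be the tautological section. Then
\[ \nabla+\alpha_1\,\partial\log|s_1|^2+\alpha_2\,\partial\log|s_2|^2 \]
is a smooth connection on $\mathcal{W}$ with scalar curvature $\alpha_1\Theta_1+\alpha_2\Theta_2$. Since $\mathcal{O}(Z_j)$ is the pullback of $L_j$, Chern--Weil theory gives \eqref{eqn: ch}.

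For the extension, note that the pullback of $X^\circ$ to $U$ is the complement of a normal crossings divisor in
\[ \mathbb{P}(L_1\oplus\mathcal{O})\times_Y\mathbb{P}(L_2\oplus\mathcal{O}). \]
Take the Deligne extension to this variety, with the same normalisation, and restrict it to the intersection of the two zero sections. This intersection is a copy of $Y$.
\end{proof}

\section{Hodge integrals}\label{sec: Hodge}

\subsection{An integral test class}
Write $|B_{2g}|/2g=u_g/w_g$ in lowest terms, and define
\[ \Xi:=\frac{1}{u_g}\lambda_g\lambda_{g-1}\in H^{4g-2}(Y;\Q). \]

\begin{lemma}\label{lem: Xi integral}
The class $\Xi$ is integral.
\end{lemma}

\begin{proof}
Let $\pi$ be the universal curve over $\Mbar_g$, let $i$ be the inclusion of its nodal locus, and let $x,y$ be the Chern roots of the conormal bundle of $i$. Mumford's Grothendieck--Riemann--Roch calculation \cite[Section~5]{Mumford} gives
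\[ (2g-1)!\,\ch_{2g-1}(\EE)=\frac{B_{2g}}{2g}\cdot\Xi_0,\qquad
\Xi_0:=\pi_\star\left(c_1(\omega_\pi)^{2g}+i_\star\frac{x^{2g-1}+y^{2g-1}}{x+y}\right). \]
The fraction is a symmetric polynomial in $x,y$ with integer coefficients, and $\pi$ and $i$ are proper and representable. So $\Xi_0$ is defined in the integral Chow ring of the smooth quotient stack $\Mbar_g$ \cite{EG}, and its pullback to $Y$ is integral.

Mumford's relation $c(\EE)c(\EE^\vee)=1$ gives $(2g-1)!\ch_{2g-1}(\EE)=(-1)^{g-1}\lambda_g\lambda_{g-1}$. Therefore both
\[ u_g\,\Xi=\lambda_g\lambda_{g-1}\qquad\text{and}\qquad w_g\,\Xi=\pm\Xi_0 \]
are integral. As $u_g$ and $w_g$ are coprime, the claim follows.
\end{proof}

\subsection{Vanishing on the boundary}

\begin{lemma}\label{lem: boundary}
If $y\in H^{2g-2}(Y;\Q)$ restricts to zero on $U$, then $\int_Y\Xi\,\psi_j\,y=0$ for $j=1,2$.
\end{lemma}

\begin{proof}
We first recall from \cite{Faber,BSZ} why $\lambda_g\lambda_{g-1}\psi_j$ pulls back to zero along the gluing map of each boundary divisor of $\Mbar_{g,2}$. There are three cases:
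\begin{itemize}
\item For a non-separating node, $\EE$ has a trivial quotient and so $\lambda_g=0$.
\item For a node separating components of genera $a,b\geqslant 1$, we have
\[ \lambda_g\lambda_{g-1}=\lambda'_a\lambda''_b\,(\lambda'_a\lambda''_{b-1}+\lambda'_{a-1}\lambda''_b), \]
where the primes indicate the two factors. This vanishes because $(\lambda'_a)^2=(\lambda''_b)^2=0$.
\item For a rational tail, both markings lie on the factor $\Mbar_{0,3}$ and so $\psi_j=0$.
\end{itemize}
Now let $E$ be a component of $Y\setminus U$. It maps into some boundary divisor. The gluing map is finite and surjects onto that divisor, so there is a smooth projective variety $E'$, generically finite and surjective over $E$, whose map to $\Mbar_{g,2}$ factors through the gluing map. Pullback from $E$ to $E'$ is injective on rational cohomology, and hence $\Xi\psi_j|_E=0$.

By \cite[Corollaire~8.2.8]{DeligneHodge}, the kernel of restriction to $U$ is spanned by classes pushed forward from the components $E$. The projection formula concludes the proof.
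\end{proof}

\subsection{Evaluation}
For $a+b=g$ we have
\begin{equation}\label{eqn: Faber}
\int_{\Mbar_{g,2}}\psi_1^a\psi_2^b\,\lambda_g\lambda_{g-1}
=\frac{(2g-1)!!}{(2a-1)!!\,(2b-1)!!}\cdot I_g,\qquad
I_g:=\frac{1}{2^{2g-1}(2g-1)!!}\cdot\frac{|B_{2g}|}{2g}.
\end{equation}
Here $I_g$ is Faber's evaluation of $\int_{\Mbar_{g,1}}\psi_1^{g-1}\lambda_g\lambda_{g-1}$ \cite{Faber}. For $a,b\geqslant 1$, the identity \eqref{eqn: Faber} is the two-point case of Faber's intersection number formula, see \cite{GP} and the proof in \cite{BS}. For $a=0$ or $b=0$ it follows from the string equation.

Define two forms of degree $g-1$:
\[
F_1(\alpha_1,\alpha_2):=\sum_{l=0}^{g-1}\binom{2g-1}{2l}\alpha_1^{g-1-l}\alpha_2^{l},\qquad
F_2(\alpha_1,\alpha_2):=F_1(\alpha_2,\alpha_1).
\]

\begin{lemma}\label{lem: evaluation}
For $j=1,2$ we have
\[ \int_{\Mbar_{g,2}}\lambda_g\lambda_{g-1}\,\psi_j\,(\alpha_1\psi_1+\alpha_2\psi_2)^{g-1}=I_g\cdot F_j(\alpha_1,\alpha_2). \]
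\end{lemma}

\begin{proof}
By symmetry we may take $j=1$. For $k+l=g-1$, the coefficient of $I_g\,\alpha_1^k\alpha_2^l$ on the left is
\[ \frac{(g-1)!}{k!\,l!}\cdot\frac{(2g-1)!!}{(2k+1)!!\,(2l-1)!!}=\frac{(2g-1)!}{(2k+1)!\,(2l)!}. \]
Here we used $2^kk!\,(2k+1)!!=(2k+1)!$ and $2^ll!\,(2l-1)!!=(2l)!$.
\end{proof}

\subsection{Integrality}
We now choose the level to suit a given prime. The same device is used in \cite{EvdG} to bound the order of $\lambda_g$.

\begin{proposition}\label{prop: integrality}
For every prime $p$ there is a level $\ell$ with the following property. Suppose that an integral class $y\in H^{2g-2}(Y;\Q)$ satisfies
\[ y|_U=r\cdot(\alpha_1\psi_1+\alpha_2\psi_2)^{g-1} \]
with $r,\alpha_1,\alpha_2\in\Q$. Then for $j=1,2$ we have
\[ v_p\big(r\cdot K_g\cdot F_j(\alpha_1,\alpha_2)\big)\geqslant 0. \]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem: Xi integral} the number $\int_Y\Xi\psi_jy$ is an integer. By Lemma~\ref{lem: boundary} we may compute it after replacing $y$ with $r(\alpha_1\psi_1+\alpha_2\psi_2)^{g-1}$. The projection formula for $t$ and Lemma~\ref{lem: evaluation} then give
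\begin{equation}\label{eqn: integer}
\frac{D_\ell}{2^{2g-1}(2g-1)!!\,w_g}\cdot r\cdot F_j(\alpha_1,\alpha_2)\in\Z.
\end{equation}
By von Staudt's theorems, $v_p(w_i)=1+v_p(2i)$ if $p-1$ divides $2i$, and $v_p(w_i)=0$ otherwise. For odd $p$, use Dirichlet's theorem to choose $\ell\geqslant3$ which is a primitive root modulo $p^2$. For $p=2$ choose $\ell=3$. In both cases
\[ v_p(\ell^{2i}-1)=v_p(2w_i)\qquad\text{for all } i\geqslant 1. \]
By \eqref{eqn: degree} we get $v_p(D_\ell)=v_p(2^gw_1\cdots w_g)$. So the first factor in \eqref{eqn: integer} has the same valuation as $K_g$.
\end{proof}

\begin{lemma}\label{lem: Kg}
The number $K_g$ is an integer, and its prime factors are at most $g$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop: integrality} to $y=\psi_1^{g-1}$. Since $F_1(1,0)=1$, we find $v_p(K_g)\geqslant 0$ for every $p$. Now let $p>g$. If $p$ divides $w_i$ for some $i\leqslant g-1$, then $2i=p-1$ and $v_p(w_i)=1$. In this case $p\leqslant 2g-1$, so $p$ also divides $(2g-1)!!$. Hence $v_p(K_g)\leqslant 0$.
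\end{proof}

\section{Divisibility}\label{sec: divisibility}

\subsection{No common zeros}
Proposition~\ref{prop: integrality} bounds the denominators of $F_1$ and $F_2$. The next lemma converts this into a bound on the denominators of $\alpha_1$ and $\alpha_2$.

\begin{lemma}\label{lem: valuation}
Let $\alpha_1,\alpha_2\in\Q$ satisfy $\min_jv_p(\alpha_j)=-a$. Then
\[ \min_j v_p\big(F_j(\alpha_1,\alpha_2)\big)\leqslant(2g-1)\,v_p(2)-(g-1)\,a. \]
\end{lemma}

\begin{proof}
Extend $v_p$ to $\overline{\Q}$ and choose square roots $x_j$ of $\alpha_j$, so that $\min_jv_p(x_j)=-a/2$. The binomial theorem gives
\[ x_1F_1\pm x_2F_2=(x_1\pm x_2)^{2g-1}. \]
The sum and difference of $x_1+x_2$ and $x_1-x_2$ are $2x_1$ and $2x_2$. So for one choice of sign we have $v_p(x_1\pm x_2)\leqslant v_p(2)-a/2$. With this sign,
\[ -\frac a2+\min_jv_p(F_j)\leqslant v_p(x_1F_1\pm x_2F_2)\leqslant(2g-1)\Big(v_p(2)-\frac a2\Big), \]
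which rearranges to the claim.
\end{proof}

\subsection{Two boundary components}

\begin{theorem}\label{thm: two boundaries}
Let $W$ be a representation of $\Gamma_g^2$ of dimension $r\geqslant1$ over an algebraically closed field, on which $T_1,T_2$ act by scalars $\zeta_1,\zeta_2$. Then $\zeta_1,\zeta_2$ are roots of unity. If $m$ is the least common multiple of their orders, then
\[ m^{g-1}\mid 2^{2g-1}K_g\cdot r\qquad\text{and}\qquad m^{\lfloor(g-1)/3\rfloor}\mid r. \]
If $\zeta_2=1$ then $m^{g-1}\mid K_g\cdot r$.
\end{theorem}

\begin{proof}
The abelianisation of $\Gamma_g^2$ is $\Z/10$ for $g=2$ and trivial for $g\geqslant 3$ \cite{Korkmaz}. Taking determinants gives $\zeta_j^{10r}=1$. We prove the divisibilities first over $\C$.\medskip

\noindent\textbf{The exponent $g-1$.} Take $\Vcal,\alpha_1,\alpha_2$ from Proposition~\ref{prop: bundle}. Fix a prime $p$ with $a:=v_p(m)\geqslant1$, so that $\min_jv_p(\alpha_j)=-a$. Choose $\ell$ as in Proposition~\ref{prop: integrality}, and let $\overline{\Vcal}$ be the extension of $\Vcal$ to $Y$. The class
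\[ y:=(g-1)!\,\ch_{g-1}(\overline{\Vcal}) \]
is integral, and by \eqref{eqn: ch} it restricts to $r(\alpha_1\psi_1+\alpha_2\psi_2)^{g-1}$ on $U$. Proposition~\ref{prop: integrality} and Lemma~\ref{lem: valuation} give
\[ v_p(rK_g)\geqslant-\min_jv_p(F_j)\geqslant(g-1)a-(2g-1)v_p(2), \]
as required. If $\zeta_2=1$ then $\alpha_2=0$ and $F_1=\alpha_1^{g-1}$, so we get $v_p(rK_g)\geqslant(g-1)a$ directly.\medskip

\noindent\textbf{The exponent $k:=\lfloor(g-1)/3\rfloor$.} Let $\Gamma'$ be the mapping class group of a genus $g$ surface with one boundary component and two marked points. The cotangent lines at the marked points define a fibration sequence
\[ B\Gamma_g^3\to B\Gamma'\to(\C\mathbb{P}^\infty)^2. \]
In the limit $g\to\infty$ the second map is surjective on integral homology, by the splitting theorem of B\"odigheimer--Tillmann \cite{BT}. The integral homology of the fibre is stable in degrees at most $(2g-2)/3$ \cite{Harer,Boldsen}. Comparing Serre spectral sequences, we see that
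\[ H_{2k}(B\Gamma';\Z)\to H_{2k}((\C\mathbb{P}^\infty)^2;\Z) \]
is already surjective in genus $g$. This map factors through the homology of the stack $\Mcal_{g,2}$, by capping the boundary. So for each $j$ there is a class $z_j\in H_{2k}(\Mcal_{g,2};\Z)$ which pairs to $1$ with $\psi_j^k$ and to $0$ with the other monomials of degree $k$. Then
\[ r\alpha_j^k=\langle k!\,\ch_k(\Vcal),z_j\rangle\in\Z \]
for $j=1,2$, which gives $m^k\mid r$.\medskip

\noindent\textbf{Other fields.} The group $\Gamma_g^2$ is finitely generated. In characteristic zero, $W$ is therefore defined over a field which embeds in $\C$.

In characteristic $q>0$, it is defined over a finitely generated $\overline{\F}_q$-algebra. Reducing modulo a maximal ideal changes neither $r$ nor the $\zeta_j$. We may thus assume that the field is $\overline{\F}_q$, so that the image $Q$ of $\Gamma_g^2$ is finite. By surjectivity of the decomposition map \cite[Theorem~33]{Serre}, the Brauer character of $W$ is an integer combination of ordinary irreducible characters of $Q$, restricted to $q$-regular elements.

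The images of $T_1,T_2$ generate a central subgroup of $Q$ of order prime to $q$. Projecting onto the relevant character of this subgroup, we may keep only those ordinary characters in which $T_1,T_2$ act by the complex lifts of $\zeta_1,\zeta_2$. Hence $r$ is an integer combination of dimensions of complex representations whose scalars have the same orders, and the result follows.
\end{proof}

\subsection{Arbitrary curves}

\begin{proof}[Proof of Theorem~\ref{thm: A}]
Choose a copy of $\Sigma_g^1$ in $\Sigma\setminus c$ avoiding the marked points, and join it by a band to a one-sided collar of $c$. This produces a copy of $\Sigma_g^2$ having $c$ as one boundary component, and hence a homomorphism
\[ \Gamma_g^2\to\Mod(\Sigma),\qquad T_1\mapsto T_c. \]
If $c$ bounds a copy of $\Sigma_g^1$, we instead remove a disc from that copy, so that $T_2\mapsto1$.

Since $T_1$ is central, each generalised eigenspace of $T_c$ is a representation of $\Gamma_g^2$. By Schur's lemma, $T_1$ and $T_2$ act by scalars on its composition factors. Apply Theorem~\ref{thm: two boundaries} to each factor and add up the dimensions.
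\end{proof}

\section{Prym representations}\label{sec: Prym}

\noindent We now construct representations attaining the bound. They are obtained by composing the action on the Prym lattice of a double cover with a Weil representation. Prym theta functions play the same role in the orbifold conformal field theories of \cite{DVV}.

\subsection{Weil representations}
Let $(\Lambda,E)$ be a unimodular symplectic lattice of rank $2g$. For $v\in\Lambda$ let
\[ \tau_v(x):=x+E(x,v)\,v \]
be the associated transvection. Fix a primitive vector $\delta$, with stabiliser $P\leqslant\Sp(\Lambda)$, and complete $e_1=\delta$ to a basis $e_1,\ldots,e_g$ of a Lagrangian summand. We use the following standard facts \cite{Weil,CMS}.
\begin{itemize}
\item For odd $m$, the group $\Sp(\Lambda/m\Lambda)$ has a Weil representation on the functions of $y\in(\Z/m)^g$. It permutes the Heisenberg operators $\rho(v)$ by the rule $s\rho(v)s^{-1}=\rho(sv)$. The operator $\rho(e_1)$ is multiplication by $\e(y_1/m)$. The transvection $\tau_{e_i}$ is multiplication by $\e(\varepsilon y_i^2/m)$, where $\varepsilon\in(\Z/m)^\times$ depends only on conventions.
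\item For $k\geqslant1$, the metaplectic double cover of $\Sp(\Lambda)$ has a Weil representation $\omega_k$ on the functions of $y\in(\Z/2k)^g$. The kernel of the double cover acts by $\pm1$, non-trivially, and a lift of $\tau_{e_1}$ independent of $k$ is multiplication by $\e(y_1^2/4k)$.
\end{itemize}

\begin{lemma}\label{lem: Weil}
For every $m\geqslant1$, the group $P$ has a non-zero representation $W_m$ in which $\tau_\delta^4$ is a scalar of order $m$. Its dimension is $m^{g-1}$ if $m$ is odd, and at most $4^gm^{g-1}$ in general.
\end{lemma}

\begin{proof}
For odd $m$, let $W_m$ consist of the functions supported on $y_1=1$. This is an eigenspace of $\rho(\delta)$, so it is preserved by $P$. The element $\tau_\delta^4$ acts on it by $\e(4\varepsilon/m)$.

Next let $m\geqslant2$ be a power of two. The representation $\omega_m\otimes\omega_1$ descends to $\Sp(\Lambda)$. Let $W_m$ be the eigenspace of $\tau_\delta$ with eigenvalue $\e(1/4m)$. It is preserved by $P$, because $\tau_\delta$ is central in $P$, and $\tau_\delta^4$ acts on it by $\e(1/m)$. It has a basis indexed by the pairs $(y,z)\in(\Z/2m)^g\times(\Z/2)^g$ with
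\[ y_1^2+mz_1^2\equiv1\pmod{4m}. \]
For each $z_1$ there are at most two solutions $y_1$, and $(y_1,z_1)=(1,0)$ is a solution. So $W_m$ is non-zero, of dimension at most $4\cdot(2m)^{g-1}\cdot2^{g-1}=4^gm^{g-1}$.

For general $m$, take the tensor product of the representations attached to its odd part and its $2$-part.
\end{proof}

\subsection{Prym lattices}

\begin{construction}\label{con: Prym}
Fix a non-zero class $\eta\in H^1(\Sigma_g^1;\Z/2)$. Its stabiliser $\Gamma_\eta\leqslant\Gamma_g^1$ has index $4^g-1$. The double cover defined by $\eta$ has genus $2g-1$ and two boundary components. Each element of $\Gamma_\eta$ has a unique lift fixing both boundary components pointwise.

Join the two boundary components by an annulus, to obtain a closed surface $S$ of genus $2g$. The deck involution extends to an involution $\iota$ of $S$ with two fixed points, both in the annulus. The \textbf{Prym lattice}
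\[ \Lambda:=\{x\in H_1(S;\Z):\iota x=-x\} \]
has rank $2g$, and half the intersection form is a unimodular form $E$ on it \cite{MumfordPrym}.

Let $\delta$ be the class of the core of the annulus. It is primitive, since the core is non-separating, and it lies in $\Lambda$. Extending lifts by the identity on the annulus gives a homomorphism $\Gamma_\eta\to P$. We define
\[ V_m:=\Ind_{\Gamma_\eta}^{\Gamma_g^1}W_m. \]
\end{construction}

We choose the sign of the intersection form $\langle-,-\rangle=2E$ so that a twist about a curve of class $v$ acts by $x\mapsto x+\langle x,v\rangle v$.

\begin{proposition}\label{prop: boundary sharp}
The representation $V_m$ has dimension $(4^g-1)\dim W_m$, and the boundary twist acts on it by a scalar of order $m$.
\end{proposition}

\begin{proof}
The boundary twist lifts to the product of the twists about the two ends of the annulus. It therefore acts on $\Lambda$ by
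\[ x\mapsto x+2\langle x,\delta\rangle\delta=\tau_\delta^4(x). \]
By Lemma~\ref{lem: Weil} it is a scalar of order $m$ on $W_m$. Being central in $\Gamma_g^1$, it acts by the same scalar on $V_m$.
\end{proof}

\subsection{Non-separating curves}

\begin{proposition}\label{prop: nonseparating sharp}
Let $p$ be an odd prime and $c\subseteq\Sigma_{g+1}^1$ a non-separating curve, so that its complement has genus $g$. In the representation $V_p$ of $\Gamma_{g+1}^1$, the twist $T_c$ has an eigenvalue of order $p$ whose multiplicity is congruent to $4(4^g-1)p^{g-1}$ modulo $p^g$.
\end{proposition}

\begin{proof}
We have $V_p=\bigoplus_{\eta\neq0}W_{p,\eta}$, where $W_{p,\eta}$ is the representation of $\Gamma_\eta$ of dimension $p^g$ given by Construction~\ref{con: Prym} in genus $g+1$. We count the eigenvalue $\e(\varepsilon/p)$.

Suppose $\eta(c)=1$. Then $T_c^2$ lifts to the twist about the connected preimage of $c$. The class of this curve is $\iota$-invariant and hence orthogonal to $\Lambda$. So $T_c^2$ is trivial on the sum of these $W_{p,\eta}$, and they contribute nothing.

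Suppose $\eta(c)=0$. Then $c$ lifts to two curves $c'$ and $c''=\iota c'$, and $T_c$ acts on $\Lambda$ by $\tau_{c'-c''}$. There are two cases:
\begin{itemize}
\item For exactly one $\eta\neq0$, the cover is trivial over the complement of $c$. Then $c'-c''=\pm\delta$, so $T_c$ is a scalar on $W_{p,\eta}$. The contribution is $0$ or $p^g$.
\item For the other $2^{2g+1}-2$ classes, the complement in $S$ of $c'$, $c''$ and the core of the annulus is connected. We may then take $e_1=\delta$ and $e_2=c'-c''$. The eigenspace is given by $y_2=\pm1$, and has dimension $2p^{g-1}$.
\end{itemize}
Adding the contributions gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: B}]
The lower bound for $N_g(m)$ follows from Theorem~\ref{thm: A}(1). The upper bound and the statement for odd $m$ follow from Lemma~\ref{lem: Weil} and Proposition~\ref{prop: boundary sharp}. For every prime $p>4^g$, Propositions~\ref{prop: boundary sharp} and~\ref{prop: nonseparating sharp} produce eigenvalues of order $p$ whose multiplicities have $p$-adic valuation exactly $g-1$. So the exponent cannot be increased.
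\end{proof}

\section{Applications}\label{sec: applications}

\subsection{Actions on finite sets}

\begin{corollary}\label{cor: cycles}
Let $\Sigma$, $c$ and $g$ be as in Theorem~\ref{thm: A}, and let $\Mod(\Sigma)$ act on a finite set. For $m\geqslant1$, let $\mu$ be the number of cycles of $T_c$ whose length is divisible by $m$. Then the conclusions (1) and (2) of Theorem~\ref{thm: A} hold for $m$ and $\mu$.

In particular, if $T_c$ has order $m$ in a finite quotient $Q$ of $\Mod(\Sigma)$, then $m^g$ divides $2^{2g-1}K_g\cdot|Q|$.
\end{corollary}

\begin{proof}
In the complex permutation representation, $\mu$ is the multiplicity of the eigenvalue $\e(1/m)$. For the last statement, let $Q$ act on itself by translation, so that $\mu=|Q|/m$.
\end{proof}

\subsection{Components of Hurwitz spaces}

\begin{proof}[Proof of Theorem~\ref{thm: C}]
Replace $b_1$ by a boundary circle and keep $b_2,\ldots,b_n$ as marked points. Call the resulting surface $\Sigma$, and let $\Pi$ be the fundamental group of $\Sigma\setminus\{b_2,\ldots,b_n\}$, based on the boundary. The group $\Mod(\Sigma)$ surjects onto the pure mapping class group of $(B,b_1,\ldots,b_n)$. It acts on $\Pi$ fixing the boundary loop, and the boundary twist acts as conjugation by this loop or its inverse.

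Let $\Omega$ be the set of surjections $\Pi\to G$ which send the boundary loop to $\gamma$ and whose conjugacy class lies in the orbit of $\varphi$. Then $\Mod(\Sigma)$ acts on $\Omega$. Each of the $N$ conjugacy classes meets $\Omega$ in a free orbit of $C_G(\gamma)/Z(G)$, and so
\[ |\Omega|=N\cdot|C_G(\gamma)/Z(G)|=N\cdot d\cdot m. \]
The boundary twist acts on $\Omega$ as conjugation by $\gamma^{\pm1}$. Since the homomorphisms are surjective, all its cycles have length $m$, and there are $dN$ of them. Now apply Corollary~\ref{cor: cycles} to a curve parallel to the boundary. If $n=1$, this curve bounds a copy of $\Sigma_g^1$.
\end{proof}

\begin{example}
Let $G=\SL_2(\F_p)$ with $p>g$, and let $\gamma$ be non-central of trace $\pm2$. Then $m=p$ and $C_G(\gamma)=\langle\gamma\rangle Z(G)$, so $d=1$. By Lemma~\ref{lem: Kg} the constant $2^{2g-1}K_g$ is prime to $p$. We conclude that
\[ p^{g-1}\mid N \]
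for every orbit, whatever the monodromies at $b_2,\ldots,b_n$.
\end{example}

\end{document}
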